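\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sing}{\mathrm{sing}}

\title[Quantum ergodicity on tree-like expanders]{Absolutely continuous spectrum implies quantum ergodicity on tree-like expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on expanders converging locally to a random tree, the eigenvectors of a Schr\"odinger operator are quantum ergodic and weakly mixing in the absolutely continuous spectrum of the limit. This removes the moment hypothesis on the Green function from the theorem of Anantharaman and Sabri, and applies to the Anderson model at every disorder. The proof shows that the absolutely continuous part of the operator generates a maximal abelian subalgebra, by a rotation argument resembling one that Freslon and Vergnioux used for free orthogonal quantum groups.
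\end{abstract}

\maketitle

\section{Introduction}

Delocalization has two meanings in the spectral theory of graphs. On an infinite graph, a Schr\"odinger operator is called delocalized at the energies where its spectrum is absolutely continuous. On a large finite graph the spectrum is discrete, and one asks instead whether the eigenvectors spread out. \emph{Quantum ergodicity} is a precise form of the second property: for most eigenvectors, the expectation of a given local observable depends only on the energy. This paper solves the problem of whether the first property implies the second, for expanders which converge locally to a tree.

Quantum ergodicity for large graphs was first proved by N.~Anantharaman and E.~Le~Masson \cite{ALM}, for regular expanders with few short cycles. The most general result that we know for tree-like graphs is due to N.~Anantharaman and M.~Sabri \cite{AS1}. It concerns bounded degrees and potentials, and it requires much more than absolute continuity. If $\zeta_z(o,y)$ is the Green function at $y$ of the limiting tree deprived of the edge $\{o,y\}$, they assume that
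\begin{equation}\label{eq:green}
\sup_{\lambda\in I,\ 0<\eta<1}\E\sum_{y\sim o}\big(\im\zeta_{\lambda+i\eta}(o,y)\big)^{-p}<\infty\qquad\text{for all }p>0 .
\end{equation}
Quantum ergodicity in the large volume limit has now been established in several models:
\begin{itemize}
\item the Anderson model on regular graphs at weak disorder \cite{AS2} and graphs converging to trees of finite cone type \cite{AS3}, by checking \eqref{eq:green},
\item periodic graphs \cite{MS} and families of Schreier graphs \cite{BLS},
\item continuous analogues, see for instance \cite{BMMP,HLMSU}.
\end{itemize}

Condition \eqref{eq:green} fails as soon as the tree has leaves, as happens for sparse Erd\H{o}s--R\'enyi graphs. It also fails for a Cauchy potential. For the Anderson model it has been obtained by perturbative arguments, whereas absolutely continuous spectrum is known to exist far from the perturbative regime \cite{AW,AgL}. Whether extended states remain ergodic there has been debated in physics \cite{DAKS,TMS}.

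\bigskip

We show that absolute continuity alone is enough. Let $\Gamma_N$ be expanders carrying Schr\"odinger operators $H_N$, and assume that they converge locally to a random tree of finite mean degree. Let $(\psi_j)$ be any orthonormal eigenbasis of $H_N$, with eigenvalues $\lambda_j$. If the limit has almost surely no singular spectrum in the closed interval $I$, then (see Theorem~\ref{thm:QE})
\begin{equation}\label{eq:main}
\lim_{\eta\downarrow0}\ \limsup_{N\to\infty}\ \sup_K\ \frac1{|\Gamma_N|}\sum_{\lambda_j\in I}\big|\langle K\psi_j,\psi_j\rangle-\langle K\rangle_{\lambda_j+i\eta}\big|^2=0 .
\end{equation}
Here $K$ runs over the contractions of a fixed finite range, and
\begin{equation}\label{eq:average}
\langle K\rangle_z=\frac{\tr\big(K\im(H_N-z)^{-1}\big)}{\tr\big(\im(H_N-z)^{-1}\big)} .
\end{equation}
Degrees and potentials may be unbounded, leaves are allowed, and only sets of macroscopic size need to expand. We also prove the corresponding statement for off-diagonal coefficients, known as quantum weak mixing. When singular spectrum is present, the upper limit in \eqref{eq:main} is at most eight times its mean mass in $I$, and the absolutely continuous components of the eigenvectors are still quantum ergodic (Theorem~\ref{thm:mixed}). In particular, the Anderson model on regular expanders with few short cycles is quantum ergodic at almost every energy of its absolutely continuous spectrum, whatever the disorder.

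\bigskip

The point of view comes from the study of radial subalgebras. T.~Pytlik \cite{Py} proved that the adjacency operator of a free group generates a maximal abelian subalgebra (MASA) of the group von Neumann algebra, and F.~R\u{a}dulescu \cite{Ra} proved that this MASA is singular. A.~Freslon and R.~Vergnioux \cite{FV} obtained the same results for free orthogonal quantum groups, and computed the joint spectral measure of left and right multiplication. Their proof involves a \emph{rotation}, which removes a strand at one end of an observable and adds one at the other end. It is a contraction for the Hilbert--Schmidt norm, so it can be iterated along an arbitrarily long word \cite[Section 3.1]{FV}.

We study maximal abelianness and the joint spectral measure in the von Neumann algebra of a unimodular random tree. In the limit, the sum in \eqref{eq:main} is bounded by the mass of the diagonal for a left-right spectral measure, so that quantum ergodicity becomes a question of maximal abelianness. An operator $X$ commuting with the Schr\"odinger operator has, at each energy, coefficients $F_n$ indexed by non-backtracking paths, on which a rotation $\rho$ acts. In \cite{FV} each rotation comes with a gain of a fixed factor. No uniform gain is available here. We use instead a monotonicity property, which gives (see Theorem~\ref{thm:key})
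\begin{equation*}
k\,\|F_n-\rho F_n\|^2\leqslant\|X\|^2\,\E\deg(o)\qquad\text{for all }k\geqslant1 .
\end{equation*}
No moment of the Green function enters this bound.

Several other ingredients have earlier sources. The vectors and the Markov chain of Section~\ref{sec:green} are versions, on the real axis, of the non-backtracking eigenvectors and transfer operators of \cite{AS1}, and are closely related to the Poisson kernel expansions of \cite{AS4}. Theorem~\ref{thm:schur} extends to random trees the irreducibility of the anisotropic principal series, due to A.~Fig\`a-Talamanca and T.~Steger \cite{FTS}. The operator algebraic reading of quantum ergodicity and weak mixing goes back to S.~Zelditch \cite{Z1,Z2}.

\bigskip

The paper is organized as follows. Section~\ref{sec:prelim} introduces local limits and their von Neumann algebras. In Section~\ref{sec:green} we describe the generalized eigenspaces of a tree, and in Section~\ref{sec:key} we prove the estimate above and study the intertwiners between these spaces. Section~\ref{sec:radial} deduces the structure of the radial subalgebra. We return to finite graphs in Section~\ref{sec:QE}, which closes with examples and with comments on the limits of the result.

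\section{Preliminaries}\label{sec:prelim}

Scalar products are linear on the left, and $\tr$ is the normalized trace on matrices.

\subsection{Networks and local limits}

\begin{de}
A \emph{network} is a locally finite graph together with a real symmetric matrix $H$ indexed by its vertices, whose off-diagonal entry $H(x,y)$ is non-zero exactly when $x\sim y$. We write $V(x)=H(x,x)$. An \emph{observable of range $r$} is a complex matrix $K$ of operator norm at most $1$ such that $K(x,y)=0$ whenever $d(x,y)>r$.
\end{de}

A network may be \emph{marked} with an observable, which isomorphisms are then required to preserve. Two connected rooted networks are close if large balls around their roots are isomorphic, with close coefficients. A sequence of finite networks \emph{converges locally} if, rooted at a uniform vertex, it converges in law \cite{BS}. The limit $(T,H,o)$ is \emph{unimodular}, meaning that the \emph{mass transport principle}
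\begin{equation*}
\E\sum_x\Phi(o,x)=\E\sum_x\Phi(x,o)
\end{equation*}
holds for every non-negative Borel function $\Phi$ of the isomorphism class of a doubly rooted network. As a consequence, a property which holds almost surely at the root holds almost surely at every vertex. A unimodular network is \emph{ergodic} if the events which do not depend on the position of the root have probability $0$ or $1$. We refer to \cite{AL} for these notions.

Our finite networks $(\Gamma_N,H_N)$ will satisfy $|\Gamma_N|\to\infty$ and the two following conditions.
\begin{itemize}
\item[(Loc)] They converge locally to a random network $(T,H,o)$, where $T$ is almost surely a tree and $\E\deg(o)<\infty$.
\item[(Exp)] For every $a>0$ there is $b>0$ such that, for all large $N$, every set of vertices $U$ with $a\leqslant|U|/|\Gamma_N|\leqslant1-a$ has at least $b|\Gamma_N|$ neighbours outside $U$.
\end{itemize}
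Expanders of bounded degree satisfy (Exp).

\begin{de}
An \emph{admissible tree} is an ergodic unimodular network, possibly marked, which is almost surely a tree with at least three ends and satisfies $\E\deg(o)<\infty$.
\end{de}

\begin{lem}\label{lem:admissible}
Assume {\rm(Loc)} and {\rm(Exp)}, and let $K_N$ be observables of range $r$. Every subsequence of $(\Gamma_N,H_N,K_N)$ has a further subsequence converging locally to an admissible tree.
\end{lem}

\begin{proof}
The coefficients of $K_N$ are bounded, so the laws are tight. Consider a subsequential limit, and suppose that some event $B$ not depending on the root has probability in $(0,1)$. Take a continuous function $\varphi$ with values in $[0,1]$ such that $\E|\varphi-1_B|\leqslant\epsilon$. We write $\varphi(x)$ for its value when the root is $x$, and we put $U_N=\{x\in\Gamma_N:\varphi(x)\geqslant1/2\}$. Call a vertex of the limit \emph{bad} if $|\varphi(x)-1_B|\geqslant1/2$. The root is bad with probability at most $2\epsilon$, so the limit points of $|U_N|/|\Gamma_N|$ lie within $2\epsilon$ of $\Pb(B)$.

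An outer neighbour $x$ of $U_N$ satisfies the closed condition $\varphi(x)\leqslant1/2\leqslant\max_{y\sim x}\varphi(y)$. In the limit, this condition forces $x$ or one of its neighbours to be bad. By mass transport, the upper limit of the proportion of outer neighbours is at most $\E[(1+\deg(o))1_{o\text{ bad}}]$. This tends to $0$ with $\epsilon$, which contradicts (Exp). Hence the limit is ergodic.

Suppose now that $T$ has almost surely at most two ends, and delete each vertex independently with probability $\epsilon$. At most two rays start from $o$, so the component of $o$ becomes almost surely finite. For some $k$, it has more than $k$ vertices with probability less than $\epsilon$. By local convergence, for large $N$ we can delete vertices of $\Gamma_N$ in such a way that at most $3\epsilon|\Gamma_N|$ vertices are deleted or lie in a component of size greater than $k$. A suitable union of the small components has density between $1/3$ and $2/3$, and all its outer neighbours are deleted vertices. For small $\epsilon$ this again contradicts (Exp).
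\end{proof}

From now until the end of Section~\ref{sec:radial}, we fix an admissible tree.

\subsection{The von Neumann algebra}

Let $M$ be the algebra of Borel functions $X$ on doubly rooted networks such that the matrices $X(x,y)$ define operators on $\ell^2(T)$ of essentially bounded norm, modulo null sets. It is a von Neumann algebra with the faithful normal trace $\tau(X)=\E X(o,o)$, see \cite[Section 5]{AL}. We put $\|X\|_2=\tau(X^*X)^{1/2}$.

Almost surely, $H$ is essentially self-adjoint on finitely supported functions. We recall the standard argument. Let $p_n\in M$ be the projection onto the vertices $x$ such that $\sum_v|H(y,v)|\leqslant n$ whenever $d(x,y)\leqslant1$. By the Schur test $Hp_n$ is bounded, so the range of $p_n$ lies in the domain of the closure of $H$. The projection $p\in M$ onto $\ker(H^*\pm i)$ therefore satisfies $p\wedge p_n=0$, whence $\tau(p)\leqslant1-\tau(p_n)\to0$.

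Let $P\in M$ be the projection onto the absolutely continuous subspace of $H$, taken tree by tree. The density of states $\mu(B)=\tau(1_B(H))$ is the sum of
\begin{equation*}
\mu_\ac(B)=\tau(P1_B(H))\qquad\text{and}\qquad\mu_\sing(B)=\tau((1-P)1_B(H)).
\end{equation*}
The first measure has a density, denoted by $g$. The second is an average of singular measures and need not be singular itself. We have $\mu_\sing(I)=0$ if and only if $H$ has almost surely no singular spectrum in $I$.

\section{The Green function on the real axis}\label{sec:green}

We first reduce to a tree whose degrees are at least $3$. We then construct orthogonal families in the generalized eigenspaces.

\subsection{The skeleton}

Let $S$ be the set of vertices $x$ such that $T\setminus\{x\}$ has at least three infinite components. It is not empty, because $T$ has three ends. Joining two vertices of $S$ when no other vertex of $S$ lies between them, we obtain a tree, the \emph{skeleton}.

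\begin{lem}\label{lem:skeleton}
Almost surely, every component $C$ of $T\setminus S$ is finite and has one or two neighbours in $S$. The degree of a vertex in $S$ is at least $3$ and at most its degree in $T$.
\end{lem}

\begin{proof}
If $C$ had three neighbours in $S$, their median would belong to both $C$ and $S$. Let each vertex of $C$ send mass $1$ to each neighbour of $C$. The mass sent by the root is at most $2$, so the mass it receives is almost surely finite, and all the components are finite. It follows that the edges of $S$ at $x$ correspond bijectively to the infinite components of $T\setminus\{x\}$.
\end{proof}

From now on, an \emph{edge} is an oriented edge $e=(e^-,e^+)$ of $S$. We denote by $\bar e$ the reversed edge, and by $S_e$ the set of vertices of $S$ which are closer to $e^+$ than to $e^-$. We write $e\to f$ if $e^+=f^-$ and $f\neq\bar e$. Since degrees are at least $3$, two edges with the same end have a common successor, and two edges with the same origin have a common predecessor.

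For a Borel function $\Phi$ of a network with a distinguished path $e_0\to\dots\to e_n$, we set
\begin{equation}\label{eq:pathmeasure}
\int\Phi=\E\sum_{e_0^-=o}\Phi(e_0,\dots,e_n),
\end{equation}
the sum being empty if $o\notin S$. By mass transport, one may place the root at any other position along the path without changing the value. For $n=0$ the total mass is at most $\E\deg(o)$.

Let $H_C$ be the restriction of $H$ to a component $C$. If $\lambda\in\R$ is not an eigenvalue of any $H_C$, we form the Schur complement
\begin{equation*}
J=(H-\lambda)_{SS}-\sum_CH_{SC}(H_C-\lambda)^{-1}H_{CS}.
\end{equation*}
It is a real symmetric nearest-neighbour matrix on $S$. If $(H-\lambda)\varphi$ vanishes outside $S$, then $\varphi$ is determined by its restriction to $S$, and $J(\varphi|_S)=((H-\lambda)\varphi)|_S$. The coefficients
\begin{equation*}
d_x=J(x,x),\qquad h_e=J(e^-,e^+)
\end{equation*}
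are rational functions of $\lambda$, with $d_x=-\lambda+O(1)$ and $h_e=O(1)$ at infinity.

For $\im z>0$, the matrix $G_z=(H-z)^{-1}$ is symmetric. Let $\zeta_z(x,y)$ be the coefficient at $(y,y)$ of the resolvent of $H$ after cutting the link between two neighbours $x,y$ of $T$. Along a geodesic $x_0,\dots,x_n$ of $T$, the resolvent identity gives the classical formula
\begin{equation}\label{eq:product}
G_z(x_0,x_n)=G_z(x_0,x_0)\prod_{i=1}^n\big(-H(x_{i-1},x_i)\,\zeta_z(x_{i-1},x_i)\big).
\end{equation}
The functions $G_z(x,x)$ and $\zeta_z(x,y)$ map the upper half-plane holomorphically into itself, so they have finite non-zero boundary values almost everywhere.

\begin{de}
An energy $\lambda\in\R$ is \emph{regular} if, almost surely, it is not an eigenvalue of any $H_C$, no $d_x$ vanishes, and all the limits $G(x,y)=\lim_{\eta\downarrow0}G_{\lambda+i\eta}(x,y)$ exist and are finite and non-zero.
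\end{de}

By Fubini's theorem, almost every $\lambda$ is regular. Fix such an energy. We have $(H-\lambda)G=1$ on $T$, hence $JG=1$ on $S$. Moreover \eqref{eq:product} gives $G(v,y)G(x,x)=G(v,x)G(x,y)$ whenever $x$ lies between $v$ and $y$. For an edge $e=(x,y)$ we put
\begin{equation*}
\alpha_e=\frac{G(x,y)}{G(x,x)},\qquad w_e=\alpha_e\alpha_{\bar e}.
\end{equation*}
Then, as functions on $S$,
\begin{equation}\label{eq:support}
G(\delta_y-\alpha_e\delta_x)=(1-w_e)\,1_{S_e}\,G(\,\cdot\,,y).
\end{equation}
Applying $J$ and evaluating at $x$, we obtain
\begin{equation}\label{eq:edge}
h_e(1-w_e)G(y,y)=-\alpha_e .
\end{equation}
In particular $h_e\neq0$ and $w_e\neq1$. Thus
\begin{equation*}
Q_e(\lambda)=d_xd_y/h_e^2
\end{equation*}
is a well-defined rational function of $\lambda$. It tends to infinity at infinity, so it is not constant. Objects attached to a second regular energy $\lambda'$ will carry a prime.

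\begin{lem}\label{lem:algebra}
Almost surely, the following statements hold.
\begin{enumerate}
\item If all the $w_e$ are real, then $\im G(x,x)=0$ for all $x\in S$.
\item If $w'_e=w_e$ for all $e$, or if $w'_e=\overline{w_e}$ for all $e$, then $Q_e(\lambda)=Q_e(\lambda')$ for all $e$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying \eqref{eq:edge} by $\alpha_{\bar e}$, and then using $(JG)(x,x)=1$, we get
\begin{equation*}
h_eG(x,y)=\frac{-w_e}{1-w_e},\qquad d_xG(x,x)=1+\sum_{e^-=x}\frac{w_e}{1-w_e}.
\end{equation*}
Since $d_x$ is real and non-zero, (1) follows. These identities also show that
\begin{equation*}
Q_e=w_e\,\frac{d_xG(x,x)\cdot d_yG(y,y)}{(h_eG(x,y))^2}
\end{equation*}
is a rational expression in the $w_f$ with real coefficients. As $Q_e$ is real, (2) follows.
\end{proof}

\subsection{Outgoing waves}

The real symmetric kernel $\im G(x,y)$ is positive semidefinite. Let $\Hh_\lambda$ be the complex Hilbert space generated by vectors $\xi_x$, $x\in T$, with
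\begin{equation*}
\langle\xi_x,\xi_y\rangle=\im G(x,y).
\end{equation*}
For a finitely supported function $a$ we write $\xi(a)=\sum a(x)\xi_x$, so that
\begin{equation}\label{eq:form}
2i\,\langle\xi(a),\xi(b)\rangle=\langle Ga,b\rangle-\langle a,Gb\rangle .
\end{equation}
Since $(H-\lambda)\im G=0$, the function $x\mapsto\xi_x$ is annihilated by $H-\lambda$. Hence the $\xi_x$ with $x\in S$ already generate $\Hh_\lambda$, and $\xi(J\delta_x)=0$ for $x\in S$. For $e=(x,y)$ we define
\begin{equation*}
\omega_e=h_e(\alpha_e\xi_x-\xi_y),\qquad m_e=\|\omega_e\|^2 .
\end{equation*}

\begin{prop}\label{prop:waves}
The vectors $\omega_e$ and $\omega_f$ are orthogonal whenever $S_e\cap S_f=\emptyset$, and
\begin{equation}\label{eq:refine}
\omega_e=\alpha_e\sum_{f:\,e\to f}\omega_f,\qquad\xi_x=G(x,x)\sum_{e^-=x}\omega_e .
\end{equation}
Given $x_0\in S$, let $\Hh^n$ be the span of the $\omega_e$ with $e$ pointing away from $x_0$ and $e^-$ at distance $n$ from $x_0$ in $S$. Then the $\Hh^n$ increase and their union is dense in $\Hh_\lambda$.
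\end{prop}

\begin{proof}
For $e=(x,y)$, let $a_e=h_e(\alpha_e\delta_x-\delta_y)$ and let $\phi_e$ be the restriction of $Ga_e$ to $S$. Then $\omega_e=\xi(a_e)$ and $J\phi_e=a_e$. By \eqref{eq:support} and \eqref{eq:edge},
\begin{equation*}
\phi_e=\alpha_e1_{S_e}\frac{G(\,\cdot\,,y)}{G(y,y)}=1_{S_e}\frac{G(\,\cdot\,,x)}{G(x,x)} .
\end{equation*}
Suppose that $S_e\cap S_f=\emptyset$. If $f\neq\bar e$, the support of $a_f$ does not meet $S_e$ and that of $a_e$ does not meet $S_f$, so both terms of \eqref{eq:form} vanish. If $f=\bar e$, both terms are equal to $h_e\alpha_e\overline{\alpha_{\bar e}}$. This proves orthogonality. We also have
\begin{equation*}
\phi_e=\alpha_e\Big(\delta_y+\sum_{f:\,e\to f}\phi_f\Big),\qquad G(\,\cdot\,,x)=G(x,x)\Big(\delta_x+\sum_{e^-=x}\phi_e\Big),
\end{equation*}
and applying first $J$ and then $\xi$ gives \eqref{eq:refine}. Thus the $\Hh^n$ increase and contain $\xi_{x_0}$. The relation $\xi_y=\alpha_e\xi_x-\omega_e/h_e$ shows by induction that their union contains all the $\xi_y$, $y\in S$.
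\end{proof}

By ergodicity, the event $\Hh_\lambda\neq0$ has probability $0$ or $1$. Let $\Sigma$ be the set of regular energies for which it has probability $1$. Since $\pi g(\lambda)=\E\im G(o,o)$ almost everywhere, $\Sigma$ coincides with $\{g>0\}$ up to a null set.

\begin{lem}\label{lem:alive}
If $\lambda\in\Sigma$, then almost surely $m_e>0$ for every edge $e$, and $\im G(x,x)>0$ for every $x\in S$.
\end{lem}

\begin{proof}
Call $e$ \emph{dead} if $\omega_e=0$. By Proposition~\ref{prop:waves}, the successors of a dead edge are dead. If two dead edges had the same end $y$, all the edges pointing away from $y$ would be dead and $\Hh_\lambda$ would vanish. So a dead edge has at least two dead successors and at most one dead predecessor. Let $t<\infty$ be the measure of the set of dead edges for \eqref{eq:pathmeasure}. The set of dead pairs $e\to f$ has measure at least $2t$ and at most $t$, hence $t=0$. The second assertion follows from
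\begin{equation}\label{eq:norm}
\im G(x,x)=\|\xi_x\|^2=|G(x,x)|^2\sum_{e^-=x}m_e . \qedhere
\end{equation}
\end{proof}

For $\lambda\in\Sigma$ we may therefore normalize: $\hat\omega_e=\omega_e/\sqrt{m_e}$. Then
\begin{equation}\label{eq:c}
\hat\omega_e=\sum_{f:\,e\to f}c(e,f)\hat\omega_f,\qquad c(e,f)=\alpha_e\sqrt{m_f/m_e},\qquad\sum_{f:\,e\to f}|c(e,f)|^2=1 .
\end{equation}
The next lemma says that the Markov chain with transitions $|c(e,f)|^2$ always has a finite stationary measure.

\begin{lem}\label{lem:stationary}
Let $\lambda\in\Sigma$. For $e=(x,y)$, put $\sigma_e=m_em_{\bar e}|G(x,x)G(y,y)/G(x,y)|^2$. Then $0<\sigma_e\leqslant1$ and $\sum_{e:\,e\to f}\sigma_e|c(e,f)|^2=\sigma_f$.
\end{lem}

\begin{proof}
If $e\to f$ and $y=e^+$, we have $\sigma_e|c(e,f)|^2=|G(y,y)|^2m_{\bar e}m_f=\sigma_{\bar f}|c(\bar f,\bar e)|^2$. Summing over $e$ gives $\sigma_{\bar f}$, which is equal to $\sigma_f$. Summing over $f$ instead gives $\sigma_e\leqslant\big(|G(y,y)|\sum_{f^-=y}m_f\big)^2$, and this is at most $1$ by \eqref{eq:norm}.
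\end{proof}

\section{The key estimate}\label{sec:key}

Fix $\lambda,\lambda'\in\Sigma$. An \emph{intertwiner} is a family of operators $X:\Hh_{\lambda'}\to\Hh_\lambda$, one for almost every network, such that $\langle X\xi'_x,\xi_y\rangle$ is a Borel function of the isomorphism class of the doubly rooted network, and such that the norms have a finite essential supremum $\|X\|$.

Let $\Kk_n$ be the $L^2$ space of paths $e_0\to\dots\to e_n$ for the measure \eqref{eq:pathmeasure}. We extend a function by one edge to the right or to the left with the maps $R,L:\Kk_n\to\Kk_{n+1}$ given by
\begin{align*}
(RF)(e_0,\dots,e_{n+1})&=F(e_0,\dots,e_n)\,c(e_n,e_{n+1}),\\
(LF)(e_0,\dots,e_{n+1})&=\overline{c'(\bar e_1,\bar e_0)}\,F(e_1,\dots,e_{n+1}).
\end{align*}
By \eqref{eq:c} and mass transport, these are isometries, with adjoints
\begin{align*}
(R^*F)(e_0,\dots,e_n)&=\sum_{e_{n+1}}\overline{c(e_n,e_{n+1})}\,F(e_0,\dots,e_{n+1}),\\
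(L^*F)(e_1,\dots,e_{n+1})&=\sum_{e_0}c'(\bar e_1,\bar e_0)\,F(e_0,\dots,e_{n+1}).
\end{align*}
The \emph{rotation} is the contraction $\rho=L^*R$ of $\Kk_n$. For $n\geqslant1$ the factor $c(e_n,e_{n+1})$ does not involve $e_0$, so we also have $\rho=RL^*$. The \emph{coefficients} of an intertwiner $X$ are the functions
\begin{equation*}
F_n(e_0,\dots,e_n)=\langle X\hat\omega'_{\bar e_0},\hat\omega_{e_n}\rangle .
\end{equation*}

\begin{thm}\label{thm:key}
The coefficients of an intertwiner belong to $\Kk_n$, and for all $n,k\geqslant1$,
\begin{equation*}
k\,\|F_n-\rho F_n\|^2\leqslant\|X\|^2\,\E\deg(o).
\end{equation*}
Consequently $F_n=R^nF_0$ for all $n$, and $RF_0=LF_0$.
\end{thm}

\begin{proof}
For fixed $e_0$ and $n$, the vectors $\hat\omega_{e_n}$ are orthonormal. Bessel's inequality thus gives
\begin{equation}\label{eq:bessel}
\|F_n\|^2\leqslant\|X\|^2\,\E\deg(o).
\end{equation}
Expanding either vector in the definition of $F_{n-1}$ by \eqref{eq:c}, we find $F_{n-1}=R^*F_n=L^*F_n$. For $n\geqslant1$, put $\Delta_n=F_n-\rho F_n=F_n-RF_{n-1}$. On the one hand $\Delta_n=(1-RR^*)F_n$, so that
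\begin{equation*}
\|\Delta_n\|^2=\|F_n\|^2-\|F_{n-1}\|^2 .
\end{equation*}
On the other hand $L^*\Delta_{n+1}=F_n-L^*RF_n=\Delta_n$, so that $\|\Delta_n\|$ is non-decreasing. Therefore
\begin{equation*}
k\|\Delta_n\|^2\leqslant\|\Delta_n\|^2+\dots+\|\Delta_{n+k-1}\|^2\leqslant\|F_{n+k-1}\|^2,
\end{equation*}
and \eqref{eq:bessel} yields the estimate. Letting $k\to\infty$, we get $F_n=RF_{n-1}$. In particular $\|F_1\|=\|F_0\|=\|L^*F_1\|$, whence $F_1=LL^*F_1=LF_0$.
\end{proof}

\begin{thm}\label{thm:schur}
Let $X:\Hh_{\lambda'}\to\Hh_\lambda$ be a non-zero intertwiner. Then almost surely $Q_e(\lambda)=Q_e(\lambda')$ for every edge $e$. If $\lambda=\lambda'$, then $X$ is a deterministic multiple of the identity.
\end{thm}

\begin{proof}
We treat first the off-diagonal part of $X$ and then its diagonal part. By ergodicity, each alternative below has probability $0$ or $1$.

\medskip\noindent\textbf{Step 1.} Suppose that $F_0$ does not vanish identically, and put $\Phi(e)=F_0(e)/\sqrt{m_em'_{\bar e}}$. The identity $RF_0=LF_0$ reads
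\begin{equation*}
\alpha_e\Phi(e)=\overline{\alpha'_{\bar f}}\,\Phi(f)\qquad\text{whenever }e\to f .
\end{equation*}
Since degrees are at least $3$, the common value depends only on the middle vertex $y$. We call it $u(y)$. For $e=(x,y)$ we then have $u(y)=\alpha_e\Phi(e)$ and $u(x)=\overline{\alpha'_{\bar e}}\,\Phi(e)$. As $S$ is connected, $u$ vanishes nowhere, and $\alpha_e/\overline{\alpha'_{\bar e}}=u(y)/u(x)$. Multiplying by the same identity for $\bar e$, we obtain $w_e=\overline{w'_e}$ for all $e$.

If $\lambda\neq\lambda'$, we conclude by Lemma~\ref{lem:algebra}(2). If $\lambda=\lambda'$, all the $w_e$ are real, which is impossible by Lemmas~\ref{lem:algebra}(1) and~\ref{lem:alive}.

\medskip\noindent\textbf{Step 2.} We may now assume that $F_0=0$, so that all the $F_n$ vanish. This means that
\begin{equation}\label{eq:offdiag}
\langle X\omega'_f,\omega_e\rangle=0\qquad\text{whenever }S_e\cap S_f=\emptyset .
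\end{equation}
Put $\beta(e)=\langle X\hat\omega'_e,\hat\omega_e\rangle$. This function is bounded. It does not vanish identically, by \eqref{eq:offdiag} and the last assertion of Proposition~\ref{prop:waves}. By \eqref{eq:c} and \eqref{eq:offdiag} we have $\beta(e)=\sum_fc'(e,f)\overline{c(e,f)}\beta(f)$, and therefore
\begin{equation*}
\sum_{f:\,e\to f}\big|\overline{c(e,f)}\beta(f)-\overline{c'(e,f)}\beta(e)\big|^2=\sum_{f:\,e\to f}|c(e,f)|^2|\beta(f)|^2-|\beta(e)|^2 .
\end{equation*}
Multiply by $\sigma_e$ and integrate over $e$. By Lemma~\ref{lem:stationary} and mass transport, the two terms on the right have the same finite integral. Hence the left-hand side vanishes. In terms of $\Psi(e)=\beta(e)\sqrt{m_e/m'_e}$, this says that
\begin{equation*}
\overline{\alpha_e}\,\Psi(f)=\overline{\alpha'_e}\,\Psi(e)\qquad\text{whenever }e\to f .
\end{equation*}

\medskip\noindent\textbf{Step 3.} Two edges with the same origin have a common predecessor, so $\Psi(f)=v(f^-)$ for some function $v$ on $S$. For $e=(x,y)$ we have $\overline{\alpha_e}\,v(y)=\overline{\alpha'_e}\,v(x)$. Thus $v$ vanishes nowhere, $w_e=w'_e$ for all $e$, and Lemma~\ref{lem:algebra}(2) applies again. If $\lambda=\lambda'$, then $v$ is constant on $S$, and so is $\beta$. By \eqref{eq:offdiag} and Proposition~\ref{prop:waves}, $X$ is then scalar on each tree. The scalar is deterministic by ergodicity.
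\end{proof}

\section{The radial subalgebra}\label{sec:radial}

\begin{de}
The \emph{radial subalgebra} of $PMP$ is the algebra $A$ of all operators $\chi(H)P$, where $\chi$ is a bounded deterministic Borel function.
\end{de}

It is isomorphic to $L^\infty(\Sigma)$. For the Cayley tree of a free group, with its edges labelled by the generators, the same construction gives the classical radial subalgebra. The following lemma connects $A$ with the previous section. We indicate the energy as a superscript when needed.

\begin{lem}\label{lem:disintegration}
Let $\theta$ be a Borel bijection of $\R$ preserving the class of the Lebesgue measure. Let $X\in PMP$ satisfy $1_B(H)X=X1_{\theta(B)}(H)$ for all Borel sets $B$. Then for almost every $\lambda$ there is an intertwiner $X_\lambda:\Hh_{\theta(\lambda)}\to\Hh_\lambda$, equal to $0$ unless $\lambda,\theta(\lambda)\in\Sigma$, such that almost surely
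\begin{equation*}
\langle1_B(H)X\delta_x,\delta_y\rangle=\frac1\pi\int_B\langle X_\lambda\xi^{\theta(\lambda)}_x,\xi^\lambda_y\rangle\,d\lambda .
\end{equation*}
\end{lem}

\begin{proof}
Since $X=PX$, the left-hand side is an absolutely continuous measure in $B$. Let $k_\lambda(x,y)/\pi$ be its density, defined by differentiation so that it is Borel in $\lambda$ and in the doubly rooted network. Extend $k_\lambda$ sesquilinearly to finitely supported functions $a,b$. The spectral measure of $Pa$ has density $\|\xi^\lambda(a)\|^2/\pi$, and
\begin{equation*}
\langle1_B(H)Xa,b\rangle=\langle X1_{\theta(B)}(H)Pa,1_B(H)Pb\rangle .
\end{equation*}
If $j$ denotes the density of the measure $B\mapsto|\theta(B)|$, it follows that
\begin{equation*}
\Big|\int_Bk_\lambda(a,b)\,d\lambda\Big|^2\leqslant\|X\|^2\int_Bj(\lambda)\|\xi^{\theta(\lambda)}(a)\|^2d\lambda\int_B\|\xi^\lambda(b)\|^2d\lambda .
\end{equation*}
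Almost surely, this holds for all rational intervals $B$ and all $a,b$ with values in $\mathbb{Q}[i]$. By Lebesgue's differentiation theorem and Fubini's theorem, for almost every $\lambda$ we have almost surely
\begin{equation*}
|k_\lambda(a,b)|\leqslant\|X\|\sqrt{j(\lambda)}\,\|\xi^{\theta(\lambda)}(a)\|\,\|\xi^\lambda(b)\|
\end{equation*}
for all such $a,b$, hence for all finitely supported $a,b$. So $k_\lambda$ is the kernel of an intertwiner.
\end{proof}

\subsection{Maximal abelianness}

\begin{thm}\label{thm:masa}
For every admissible tree, $A$ is maximal abelian in $PMP$.
\end{thm}

\begin{proof}
If $X\in PMP$ commutes with $A$, Lemma~\ref{lem:disintegration} applies with $\theta=\mathrm{id}$. By Theorem~\ref{thm:schur}, for almost every $\lambda\in\Sigma$ the operator $X_\lambda$ is a deterministic scalar $\chi(\lambda)$, with $|\chi(\lambda)|\leqslant\|X\|$. The function $\chi(\lambda)=\E k_\lambda(o,o)/(\pi g(\lambda))$ is measurable, and taking $B=\R$ in the lemma gives $X=\chi(H)P$.
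\end{proof}

\subsection{Weak mixing and singularity}

\begin{thm}\label{thm:mixing}
Let $s\neq0$. If $X\in PMP$ satisfies $e^{itH}Xe^{-itH}=e^{its}X$ for all $t\in\R$, then $X=0$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:disintegration} applies with $\theta(\lambda)=\lambda-s$. A non-constant rational function is not periodic, so for each tree and each edge the equation $Q_e(\lambda)=Q_e(\lambda-s)$ has finitely many solutions. By Fubini's theorem, for almost every $\lambda$ it almost surely fails for all edges. Theorem~\ref{thm:schur} then gives $X_\lambda=0$.
\end{proof}

The same argument gives an analogue of R\u{a}dulescu's theorem, which is not needed below.

\begin{cor}
Assume that all degrees in $T$ are at least $3$, and that there is no constant $c$ such that almost surely $V(x)+V(y)=c$ for all $x\sim y$. Then every unitary of $PMP$ normalizing $A$ belongs to $A$.
\end{cor}

\begin{proof}
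Such a unitary $X$ induces a non-singular automorphism $\theta$ of $\Sigma$, which we extend by the identity, and Lemma~\ref{lem:disintegration} applies. If $\theta$ moved a set of positive measure, there would be an energy with $\theta(\lambda)\neq\lambda$ and $X_\lambda\neq0$. Here $S=T$ and $Q_e(\lambda)=(V(x)-\lambda)(V(y)-\lambda)/H(x,y)^2$, so Theorem~\ref{thm:schur} would give $V(x)+V(y)=\lambda+\theta(\lambda)$ for all $x\sim y$. Thus $\theta=\mathrm{id}$, and Theorem~\ref{thm:masa} concludes.
\end{proof}

\section{Quantum ergodicity}\label{sec:QE}

In this section $(\Gamma_N,H_N)$ satisfies (Loc) and (Exp), and $(\psi_j)$ is an arbitrary orthonormal eigenbasis of $H_N$, with eigenvalues $\lambda_j$. We fix $r$, and $\sup_K$ always runs over the observables of range $r$ on $\Gamma_N$.

\subsection{The spectral measure}

\begin{lem}\label{lem:traces}
Suppose that $(\Gamma_N,H_N,K_N)$ converges locally to $(T,H,K,o)$. Let $W$ be a product of operators $K$, $K^*$ and $\varphi(H)$ with $\varphi$ bounded and continuous, and let $W_N$ be the same product on $\Gamma_N$. Then $\tr(W_N)\to\tau(W)$.
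\end{lem}

\begin{proof}
Couple the rooted networks so that they converge almost surely, and identify larger and larger balls around the roots. Then $K_N\to K$ and $K_N^*\to K^*$ strongly. Moreover $H_N\to H$ on finitely supported functions, which form a core for $H$. This implies strong resolvent convergence, so $\varphi(H_N)\to\varphi(H)$ strongly \cite[Theorems VIII.25 and VIII.20]{RS}. Thus $W_N(o,o)\to W(o,o)$ boundedly, and we take expectations.
\end{proof}

For $Y\in M$, let $\nu_Y$ be the joint spectral measure of the left and right actions of $H$ at the vector $Y\in L^2(M)$:
\begin{equation*}
\int\varphi_1(\lambda')\varphi_2(\lambda)\,d\nu_Y(\lambda',\lambda)=\tau\big(Y^*\varphi_1(H)Y\varphi_2(H)\big).
\end{equation*}
For a matrix $Y_N$ on $\Gamma_N$, the same formula defines
\begin{equation*}
\nu_{Y_N}=\frac1{|\Gamma_N|}\sum_{i,j}|\langle Y_N\psi_j,\psi_i\rangle|^2\,\delta_{(\lambda_i,\lambda_j)}.
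\end{equation*}
By the mean ergodic theorem, the averages over $t$ of $e^{-its}e^{itH}Ye^{-itH}$ converge in $L^2(M)$. Their limit $Y^{(s)}$ belongs to $M$, has norm at most $\|Y\|$, and satisfies
\begin{equation}\label{eq:line}
\nu_Y\big(\{(\lambda+s,\lambda):\lambda\in I\}\big)=\|Y^{(s)}1_I(H)\|_2^2 .
\end{equation}
On almost every tree we have $e^{itH}Y^{(s)}=Y^{(s)}e^{it(H+s)}$ for all $t$. Hence $Y^{(s)}$ preserves the absolutely continuous and the singular subspaces, that is, it commutes with $P$.

\begin{thm}\label{thm:QE}
Assume {\rm(Loc)} and {\rm(Exp)}, and let $I\subset\R$ be closed. Then
\begin{equation}\label{eq:QE}
\limsup_{\eta\downarrow0}\ \limsup_{N\to\infty}\ \sup_K\ \frac1{|\Gamma_N|}\sum_{\lambda_j\in I}\big|\langle K\psi_j,\psi_j\rangle-\langle K\rangle_{\lambda_j+i\eta}\big|^2\leqslant8\mu_\sing(I).
\end{equation}
Moreover, for every $s\in\R$ and every sequence $\epsilon_N\geqslant0$ tending to $0$,
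\begin{equation}\label{eq:QM}
\limsup_{N\to\infty}\ \sup_K\ \frac1{|\Gamma_N|}\sum_{\lambda_j\in I}\ \sum_{\substack{i\neq j\\|\lambda_i-\lambda_j-s|\leqslant\epsilon_N}}|\langle K\psi_j,\psi_i\rangle|^2\leqslant8\mu_\sing(I).
\end{equation}
Both limits are therefore zero if $H$ has almost surely no singular spectrum in $I$.
\end{thm}

\begin{proof}
Fix $\eta>0$, and take $s=0$ in the case of \eqref{eq:QE}. Choose observables $K_N$ and a subsequence realizing the upper limit in $N$. By Lemma~\ref{lem:admissible} we may assume that the marked networks converge to an admissible tree $(T,H,K,o)$. Let $p_\eta$ be the Poisson kernel, put $\mu_K(B)=\tau(K1_B(H))$, and set
\begin{equation*}
\ell=\frac{p_\eta*\mu_K}{p_\eta*\mu},\qquad Y=K-\ell(H),\qquad Y_N=K_N-\ell(H_N).
\end{equation*}
The functions $\lambda\mapsto\langle K_N\rangle_{\lambda+i\eta}$ are bounded by $1$. By Lemma~\ref{lem:traces} and the equicontinuity of the numerator and denominator in \eqref{eq:average}, they converge to $\ell$ locally uniformly. The empirical measures of the $\lambda_j$ are tight, so we may replace $\langle K_N\rangle_{\lambda_j+i\eta}$ by $\ell(\lambda_j)$.

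For every $\epsilon>0$ and large $N$, the sum to be estimated is then at most the mass given by $\nu_{Y_N}$ to the closed set $\{\lambda\in I,\ |\lambda'-\lambda-s|\leqslant\epsilon\}$. By Lemma~\ref{lem:traces}, $\nu_{Y_N}\to\nu_Y$ weakly. Let $N\to\infty$ and then $\epsilon\to0$. In view of \eqref{eq:line} and $\|Y\|\leqslant2$, the upper limit is at most
\begin{equation}\label{eq:split}
\|Y^{(s)}1_I(H)\|_2^2\leqslant\|Y^{(s)}P1_I(H)\|_2^2+4\mu_\sing(I).
\end{equation}
If $s\neq0$, the first term on the right vanishes by Theorem~\ref{thm:mixing}, and we are done.

Let $s=0$. By Theorem~\ref{thm:masa}, $K^{(0)}P=\chi(H)P$ with $|\chi|\leqslant1$. Let $g_K$ be the density of $B\mapsto\tau(KP1_B(H))$. This measure does not change when $K$ is replaced by $K^{(0)}$, so $\chi g=g_K$. Hence
\begin{equation*}
(\chi-\ell)g=(g_K-p_\eta*\mu_K)+\ell\,(p_\eta*\mu-g).
\end{equation*}
The total variation of $\mu_K-g_K\,d\lambda$ is dominated by $\mu_\sing$, and $|\chi-\ell|\leqslant2$. The first term on the right of \eqref{eq:split} is therefore
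\begin{equation}\label{eq:smooth}
\int_I|\chi-\ell|^2g\leqslant2\|g_K-p_\eta*g_K\|_1+2\|g-p_\eta*g\|_1+4\int_Ip_\eta*\mu_\sing .
\end{equation}

It remains to let $\eta\to0$, uniformly in the marking. Put $g_y(\lambda)=\im G(y,o)/\pi$. Then $g_K=\E\sum_yK(o,y)g_y$, and the function under the expectation has $L^1$ norm at most $1$. So both norms in \eqref{eq:smooth} are bounded by
\begin{equation*}
\kappa(\eta)=\E\min\Big(2,\sum_{d(o,y)\leqslant r}\|g_y-p_\eta*g_y\|_1\Big).
\end{equation*}
This quantity depends only on the unmarked limit, and it tends to $0$ by dominated convergence. Finally $\limsup_{\eta\downarrow0}\int_Ip_\eta*\mu_\sing\leqslant\mu_\sing(I)$, because $I$ is closed.
\end{proof}

In \cite{AS1} the average $\langle K\rangle_z$ is defined with the Green function of the universal cover of $\Gamma_N$. For fixed $\eta$ the difference disappears as $N\to\infty$, since the covers have the same local limit. Condition \eqref{eq:green} excludes singular spectrum in the interior of $I$, so Theorem~\ref{thm:QE} contains their quantum ergodicity theorem.

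\subsection{Mixed spectrum}

Singular spectrum may meet every interval. We can then separate it from the rest by approximating $P$ on the finite graphs.

\begin{lem}\label{lem:PN}
There are matrices $0\leqslant P_N\leqslant1$, independent of the observables, such that Lemma~\ref{lem:traces} remains true for products which also involve $P$, this factor being replaced by $P_N$ in $W_N$.
\end{lem}

\begin{proof}
The kernel of $P$ is square integrable for the measure $\E\sum_y$ on unmarked doubly rooted networks. Consider the sets on which $d(x,y)\leqslant k$ and the balls of radius $k$ around $x$ and $y$ have at most $l$ vertices. They are open and closed, have finite measure and exhaust the space. So $P$ is a $\|\cdot\|_2$-limit of real symmetric kernels given by bounded continuous functions supported on such sets. By the Schur test, each of these kernels defines operators of uniformly bounded norm on all networks.

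Apply to these operators the function $t\mapsto\min(1,\max(0,t))$. It fixes $P$ and, being $1$-Lipschitz, does not increase $\|\cdot\|_2$-distances between self-adjoint elements. We obtain positive contractions $\Pi^k\in M$ with $\|\Pi^k-P\|_2\leqslant2^{-k}$, and counterparts $\Pi^k_N$ on $\Gamma_N$ to which the proof of Lemma~\ref{lem:traces} applies. Let $k(N)\to\infty$ so slowly that $\|\Pi^{k(N)}_N-\Pi^k_N\|_2\leqslant2^{2-k}$ for all $k\leqslant k(N)$, and take $P_N=\Pi_N^{k(N)}$. Replacing $P_N$ and $P$ by $\Pi^k_N$ and $\Pi^k$ changes the traces of a given product by $O(2^{-k})$, which proves the lemma.
\end{proof}

In particular the $P_N$ are asymptotically projections, and they asymptotically commute with bounded continuous functions of $H_N$, for the norm $\|\cdot\|_2$. We regard $\tilde\psi_j=P_N\psi_j$ as the absolutely continuous component of $\psi_j$.

\begin{thm}\label{thm:mixed}
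Assume {\rm(Loc)}, {\rm(Exp)} and $\mu_\ac\neq0$. Then $|\Gamma_N|^{-1}\sum_j\|\tilde\psi_j\|^2\delta_{\lambda_j}$ converges weakly to $\mu_\ac$, and
\begin{equation*}
\lim_{\eta\downarrow0}\ \limsup_{N\to\infty}\ \sup_K\ \frac1{|\Gamma_N|}\sum_j\Big|\langle K\tilde\psi_j,\tilde\psi_j\rangle-\|\tilde\psi_j\|^2\,\frac{\langle P_NKP_N\rangle_{\lambda_j+i\eta}}{\langle P_N^2\rangle_{\lambda_j+i\eta}}\Big|^2=0 .
\end{equation*}
\end{thm}

\begin{proof}
The first assertion is a case of Lemma~\ref{lem:PN}. For the second one, we follow the proof of Theorem~\ref{thm:QE} with $I=\R$ and $s=0$. By Lemma~\ref{lem:PN} the ratio converges to $\ell=(p_\eta*g_K)/(p_\eta*g)$, and $\nu_{Y_N}\to\nu_Y$ for
\begin{equation*}
Y_N=P_NK_NP_N-P_N^2\,\ell(H_N),\qquad Y=PKP-P\ell(H).
\end{equation*}
Now $Y^{(0)}=(\chi-\ell)(H)P$, and \eqref{eq:smooth} holds without its last term. The upper limit in $N$ is thus at most $4\kappa(\eta)$.
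\end{proof}

\subsection{Examples}

Let $\Gamma_N$ be $(q+1)$-regular graphs which satisfy (Exp) and converge locally to the regular tree, with $|\Gamma_N|\geqslant N$. The \emph{Anderson model} is the sum $H_N$ of the adjacency matrix and of a potential whose values are independent, with a common bounded density $v$. By the bounded differences inequality and the Borel--Cantelli lemma, (Loc) holds almost surely, the limit being the Anderson model on the tree.

\begin{cor}\label{cor:anderson}
For the Anderson model with any bounded density $v$, almost surely the left-hand sides of \eqref{eq:QE} and \eqref{eq:QM} are at most $8\|v\|_\infty|I\setminus\Sigma|$ for every closed set $I$. They vanish if $I$ is contained in $\Sigma$ up to a null set. For almost every $\lambda\in\Sigma$, they are $o(\mu(I))$ when $I=[\lambda-\delta,\lambda+\delta]$ and $\delta\to0$.
\end{cor}

\begin{proof}
We use spectral averaging. We have $G_z(o,o)=(V(o)-Z(z))^{-1}$, where $\im Z(z)>0$ and $Z$ is independent of $V(o)$. If $\tilde v$ is the Poisson extension of $v$ to the upper half-plane, integration over $V(o)$ gives $\E\im G_z(o,o)=\pi\,\E\tilde v(Z(z))$. Hence $\mu$ has a density bounded by $\|v\|_\infty$, equal almost everywhere to $\lim_{\eta\downarrow0}\E\tilde v(Z(\lambda+i\eta))$.

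For $\lambda\in\Sigma$, Lemma~\ref{lem:alive} shows that $\im Z(\lambda+i0)>0$ almost surely. By dominated convergence the limit is then $\E\tilde v(Z(\lambda+i0))=g(\lambda)$. So $\mu_\sing(\Sigma)=0$ and $\mu_\sing(I)\leqslant\|v\|_\infty|I\setminus\Sigma|$. The last assertion follows from Lebesgue's differentiation theorem.
\end{proof}

This covers the resonant regime of M.~Aizenman and S.~Warzel \cite{AW}, where $\Sigma$ extends beyond $[-2\sqrt q,2\sqrt q]$. It also covers the intervals of absolutely continuous spectrum found for large $q$ by A.~Aggarwal and P.~Lopatto \cite{AgL}, up to the mobility edges.

As a second example, let $\Gamma_N$ be the giant component of the Erd\H{o}s--R\'enyi graph on $N$ vertices with mean degree $d>1$, and let $H_N$ be its adjacency matrix. It converges locally, in probability, to the Poisson Galton--Watson tree conditioned to be infinite. By \cite{LM}, for every $a>0$ there is $b>0$ such that, with high probability, every partition of $\Gamma_N$ into two sets of size at least $aN$ is crossed by at least $bN$ edges. Since the mean square degree stays bounded, this gives the vertex expansion required in (Exp). Thus every subsequence has a further subsequence along which (Loc) and (Exp) hold almost surely, and Theorem~\ref{thm:QE} applies. A.~Arras and C.~Bordenave \cite{AB} proved that $\mu_\ac\neq0$ when $d$ is large enough, and Theorem~\ref{thm:mixed} then applies as well.

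\subsection{Concluding remarks}

Neither expansion nor the absence of eigenvalues can be dropped if both \eqref{eq:QE} and \eqref{eq:QM} are to vanish. Take $s=0$, and let $\epsilon_N$ tend to $0$ slowly. Suppose first that the unmarked limit is ergodic but that (Exp) fails for sets $U_N$ of limiting density $a\in(0,1)$. Then $K_N=1_{U_N}$ converges to a scalar on each tree, and $\nu_Y$ is the measure $a(1-a)\mu$ carried by the diagonal. Next, if $K_N$ is diagonal with independent random signs, then $\nu_Y=\E(\mu_o\otimes\mu_o)$, where $\mu_o$ is the spectral measure at the root. This charges the diagonal as soon as $H$ has eigenvalues with positive probability.

Some questions remain. The proof goes through a compactness argument and gives no rate in $N$. It says nothing about singular continuous spectrum. Moreover, the observable is arbitrary but is the same for all eigenvectors, so Corollary~\ref{cor:anderson} does not determine the multifractal exponents discussed in \cite{DAKS,TMS}. Finally, for quantum groups the left-right spectral measure of the complement of the radial subalgebra is absolutely continuous \cite{FV}. We do not know for which admissible trees this stronger property holds.

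\end{document}
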